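\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathbf D}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\epsilon}
\newcommand{\br}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}
\title[Finite-energy blow-up for the self-dual CSS]{Finite-energy blow-up for the self-dual Chern--Simons--Schr\"odinger equation: arbitrary profiles, unconditional uniqueness, and instability}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the self-dual Chern--Simons--Schr\"odinger equation with equivariance index $m\ge1$ and determine all of its finite-energy solutions that blow up in finite time. First, every $z^*\in H^1_m$, of any size, is the asymptotic profile of a pseudoconformal blow-up solution with prescribed speed and phase. Second, these data determine the solution in the energy class, and there are no other blow-up solutions in that class. Third, each of these solutions is unstable. Nearby solutions that avoid the singularity turn their phase by $\pm(m+1)\pi$ and converge to one and the same continuation. As a consequence, scattering holds for an open dense set of data in $L^2_m$ and in $H^1_m$, with no restriction on the charge.

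Existence, conditional uniqueness, and instability were proved by Kim and Kwon for small, regular profiles that degenerate at the origin. The blow-up rate was classified by Kim in $H^3_m$. Our proof rests on a local smoothing estimate for the linear equation satisfied by the Bogomol'nyi derivative of the solution.
\end{abstract}
\maketitle

\section{Introduction}

The self-dual Chern--Simons--Schr\"odinger equation of Jackiw and Pi \cite{JP} is an $L^2$-critical gauged Schr\"odinger equation on the plane with explicit static solitons. In this work we construct a blow-up solution for every finite-energy asymptotic profile (Theorem \ref{thm:exist}). We show that this accounts for each finite-energy blow-up solution exactly once (Theorems \ref{thm:rigid} and \ref{thm:uniq}), and we describe the nearby dynamics (Theorem \ref{thm:instab}).

\subsection{The equivariant equation and the static solution}

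Throughout the paper, $m\ge1$ is an integer. For fields $u(t,r)e^{im\theta}$ in the Coulomb gauge, the equation is
\begin{equation}\tag{CSS}\label{CSS}
i\partial_tu+\Big(\partial_{rr}+\frac1r\partial_r\Big)u-\frac{a_u^2}{r^2}u+\Big(\int_r^\infty a_u|u|^2\frac{dr'}{r'}\Big)u+|u|^2u=0,
\end{equation}
where $a_u=m+A_\theta[u]$ and $A_\theta[u]=-\frac12\int_0^r|u|^2r'dr'$. Write $\|\cdot\|$ for the norm of $L^2=L^2_m=L^2(2\pi r\,dr)$. The energy space $H^1_m$ consists of the $f$ with $f,\partial_rf,f/r\in L^2$, and $H^{1,1}_m$ is its subspace on which $rf\in L^2$. The conserved charge and energy are
\[
M[u]=\|u\|^2,\qquad E[u]=\tfrac12\|\D_uu\|^2,\qquad\text{where }\D_u=\partial_r-\frac{a_u}{r}.
\]
The static solution
\[
Q(r)=\sqrt8(m+1)\frac{r^m}{1+r^{2m+2}}
\]
satisfies $\D_QQ=0$. Set $f_{\lambda,\gamma}=e^{i\gamma}\lambda^{-1}f(\cdot/\lambda)$. The equation is invariant under $L^2$-scaling, phase rotation, the time reversal $u\mapsto\overline u(-t)$, and the pseudoconformal transform
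\[
[\mathcal Cu](t,r)=|t|^{-1}e^{ir^2/4t}u(-1/t,r/|t|).
\]
In particular, $\mathcal CQ=e^{ir^2/4t}Q_{|t|,0}$ blows up at $t=0$.

\subsection{Pseudoconformal blow-up and main results}

We say that an $H^1_m$-solution on $(-T,0)$ has \emph{blow-up data}
\[
(\ell,\gamma^*,z^*)\in\mathcal P:=(0,\infty)\times\R/2\pi\mathbb Z\times H^1_m
\]
at $0^-$ if
\begin{equation}\label{data}
u(t)-Q_{\ell|t|,\gamma^*}\to z^*\quad\text{in }L^2\text{ as }t\to0^-.
\end{equation}
Such a solution has no $L^2$ limit, so it blows up at $t=0$, and it determines its data. Blow-up data at $0^+$ are defined in the same way.

For the $L^2$-critical NLS, solutions of this type were constructed by Bourgain and Wang \cite{BW} and shown to be unstable by Merle, Rapha\"el, and Szeftel \cite{MRS}. For \eqref{CSS}, the closest earlier work is that of Kim and Kwon \cite{KK1}. They assume that $z^*(r)e^{-i(m+2)\theta}$ is small in $H^s(\R^2)$ for some $s>m+3$, which forces $z^*=O(r^{m+2})$. They construct a solution with profile $z^*$ and prove that it is unique among solutions within $H^1$-distance $c|t|$ of their ansatz. They also find a one-sided family of scattering perturbations which rotate abruptly near $t=0$.

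Later, Kim and Kwon \cite{KK2} constructed a codimension one set of regular blow-up data. Kim, Kwon, and Oh \cite{KKO2} proved that every $H^1_m$-solution blowing up at $t=0$ satisfies $u(t)-Q_{\lambda(t),\gamma(t)}\to z^*$ in $L^2$, with $z^*\in H^1_m$ and $\lambda(t)\lesssim|t|$. Kim \cite{Ki} improved this to \eqref{data} for $H^3_m$-solutions. Finite-energy solutions with the threshold charge $M[Q]$ were classified by Li and Liu \cite{LL}.

Our first result removes all the assumptions of \cite{KK1} on the profile, except for the necessary one.

\begin{thm}[Existence for arbitrary profiles]\label{thm:exist}
Every $(\ell,\gamma^*,z^*)\in\mathcal P$ is the blow-up data at $0^-$ of an $H^1_m$-solution to \eqref{CSS}.
\end{thm}

To state the converse, put $\widetilde\D z=\partial_rz+\frac1r(m+2-A_\theta[z])z$.

\begin{thm}[Rigidity in the energy space]\label{thm:rigid}
Every $H^1_m$-solution that blows up as $t\to0^-$ has blow-up data $(\ell,\gamma^*,z^*)\in\mathcal P$, and the error in \eqref{data} is $O(|t|^{1/2})$. There are $\lambda(t)=\ell|t|(1+O(|t|^{1/2}))$ and $\gamma(t)=\gamma^*+O(|t|^{1/2})$ such that
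\begin{equation}\label{H1conv}
u(t)-e^{ir^2/4t}Q_{\lambda(t),\gamma(t)}\to z^*\quad\text{in }H^1_m.
\end{equation}
Moreover,
\begin{equation}\label{ME}
M[u]=M[Q]+\|z^*\|^2,\qquad E[u]=\tfrac18\ell^2\|rQ\|^2+\tfrac12\|\widetilde\D z^*\|^2.
\end{equation}
\end{thm}

\begin{thm}[Unconditional uniqueness]\label{thm:uniq}
Two $H^1_m$-solutions on $(-T,0)$ with the same blow-up data are equal.
\end{thm}

Thus the maximal $H^1_m$-solutions that blow up at $0^-$ are in bijection with $\mathcal P$. By time reversal, the same is true at $0^+$. The next theorem links the two families.

\begin{thm}[Universal rotational instability]\label{thm:instab}
Let $u$ be the maximal solution with data $(\ell,\gamma^*,z^*)$ at $0^-$, and let $u^+$ be the one with data $(\ell,\gamma^*+(m+1)\pi,z^*)$ at $0^+$. There are $T_1,C>0$, depending only on $m$ and an upper bound for $M[u]+E[u]$, such that $u$ exists on $[-T_1,0)$, $u^+$ exists on $(0,T_1]$, and the following hold.
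\begin{enumerate}
\item There is a continuous family of solutions $u^{(\eta)}\in C([-T_1,T_1];H^1_m)$, $0<|\eta|\le\eta^*$, such that $u^{(\eta)}(t)\to u(t)$ in $H^1_m$ as $\eta\to0$, for each $t\in[-T_1,0)$. Uniformly for $|t|\le T_1$,
\[
\big\|u^{(\eta)}(t)-Q_{\ell\sqrt{t^2+\eta^2},\,\gamma^*+(m+1)\arg(-t+i\eta)}-z^*\big\|\le C|t|^{1/2}+o_{\eta\to0}(1).
\]
\item Let $u_n$ be any maximal solutions with $u_n(t_0)\to u(t_0)$ in $H^1_m$ for some $t_0<0$. If they all blow up at times in $(t_0,T_1]$, these times tend to $0$. If they all exist on $[t_0,T_1]$, then for each $t\in(0,T_1]$ we have $u_n(t)\to u^+(t)$ in $H^1_m$ and
\[
\limsup_{n\to\infty}\big||\gamma_n(t)-\gamma_n(-t)|-(m+1)\pi\big|\le Ct^{1/2}.
\]
Here $\gamma_n$ is the continuous phase of the soliton part of $u_n$, defined in Section \ref{ss:decomp}.
\end{enumerate}
\end{thm}

Since $T_1$ is uniform on bounded sets, we obtain a global consequence.

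\begin{cor}[Generic scattering]\label{cor}
In each of the spaces $L^2_m$, $H^1_m$, and $H^{1,1}_m$, the initial data whose solutions are global and scatter in $L^2$ in both time directions form an open dense set.
\end{cor}

\emph{Comments on the main results.}

1. \emph{Relation to earlier results.} For the profiles allowed in \cite{KK1}, Theorem \ref{thm:uniq} identifies our solution with the one constructed there. For those profiles, \cite{KK1} also gives higher-order error bounds and existence on all of $(-\infty,0)$, which we do not claim in general. Theorem \ref{thm:rigid} extends the classification of rates in \cite{Ki} from $H^3_m$ to $H^1_m$. In particular, it excludes infinite phase rotation, a question left open in \cite{KKO2}.

2. \emph{The rotational instability conjecture.} It was conjectured in \cite{KK2,Ki} that the blow-up data form a manifold of codimension one, and that the other nearby solutions rotate by a fixed angle and then spread out. Theorem \ref{thm:instab}(2) proves the assertion on rotation and spreading, for all perturbations in the energy space. We do not address the manifold structure.

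3. \emph{The assumption $m\ge1$.} It is used mainly through $rQ\in L^2$. For $m=0$, Theorems \ref{thm:exist} and \ref{thm:rigid} are false: the pseudoconformal rate does not occur at finite energy \cite{KKO2}, while a continuum of other rates does \cite{KKO3}.

\subsection{Strategy of the proof}

1. \emph{The Bogomol'nyi derivative.} We work with $w=\D_uu$, whose $L^2$ norm is conserved. By the conjugation identity of Kim, Kwon, and Oh \cite{KKO1} (see \cite{KK2} for its linear version), $w$ solves a Schr\"odinger equation with a real potential. We split $w$ into a multiple of the zero mode $rQ$ and a remainder $v$. By the nonlinear coercivity of \cite{KKO2}, even a large radiation is perturbative for short times.

2. \emph{Local smoothing.} On each time interval where the scale is nearly constant, we bound $v/r$ in $L^2_{t,r}$ by the conserved energy. The linear theory follows Kato \cite{Ka}. Estimates of this kind were combined with modulation analysis for Schr\"odinger maps in \cite{GKT,GNT}.

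3. \emph{Motion along a line.} In the variable $\zeta=\lambda e^{i\gamma/(m+1)}$, the formal modulation laws of \cite{KK1} read $\zeta_{tt}=0$. (A complex parameter is also used for $m=0$ in \cite{KKO3}.) Along a line, the lengths of the intervals in step 2 vary geometrically, so the errors are summable. Blow-up means that the line hits the origin. If it narrowly misses, $\arg\zeta$ changes by about $\pm\pi$.

4. \emph{Existence and uniqueness.} We obtain blow-up solutions as limits of solutions that miss the origin, by the compactness method of \cite{Me,MRS,KK1}. For uniqueness, we prove that $v$ has a strong $L^2$ limit determined by $z^*$. We then repeat the estimates for a difference of two solutions.

\subsection*{Organization of the paper}
Section \ref{s:prelim} collects preliminaries, and Section \ref{s:lin} contains the linear theory. Section \ref{s:mod} derives the modulation estimates and the main bootstrap lemma. Sections \ref{s:rigid}, \ref{s:exist}, and \ref{s:uniq} treat rigidity, existence and instability, and uniqueness, respectively.

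\section{Notations and preliminaries}\label{s:prelim}

\subsection{Basic notations}
We write
\[
k=m+1,\qquad\Lambda=1+r\partial_r,\qquad\Delta_k=\partial_{rr}+\tfrac1r\partial_r-\tfrac{k^2}{r^2},\qquad f_\lambda=f_{\lambda,0}.
\]
When a scale $\lambda$ is given, $y=r/\lambda$ and $\br y=(1+y^2)^{1/2}$. The $L^2$ inner product is $\br{f,g}$, linear in $f$, and $(f,g)_r=\Re\br{f,g}$. We have
\[
\|f\|_{\dot H^1}^2:=\|\partial_rf\|^2+m^2\|f/r\|^2=\|(\partial_r-\tfrac mr)f\|^2,\qquad\|f\|_{L^\infty}\lesssim\|f\|_{\dot H^1}.
\]
The dual of $H^1_m$ is denoted by $H^{-1}$. We fix a smooth cutoff $\chi$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\subsection{Local theory}
We use the following facts from \cite{LS} and \cite[Section 2.6]{KK1}. The equation is locally well-posed in $L^2_m$ and in $H^1_m$, with the same lifespan, and with continuous dependence on compact subintervals of the lifespan. At a finite blow-up time, $\|u(t)\|_{\dot H^1}\to\infty$. A solution scatters in a given time direction if and only if its $L^4_{t,x}$ norm on that half of its lifespan is finite. This property is open in $L^2_m$.

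The local conservation of charge reads
\begin{equation}\label{at}
\partial_ta_u=r\Im(\overline u\,\D_uu).
\end{equation}
It gives $\partial_t\|\psi u\|^2=4\Im\br{\psi'\D_uu,\psi u}$ for bounded Lipschitz $\psi\ge0$. Hence
\begin{equation}\label{weight}
\|\psi u(t)\|\le\|\psi u(t')\|+2\Big|\int_{t'}^t\|\psi'\D_uu\|\,dt''\Big|.
\end{equation}
By monotone convergence, \eqref{weight} also holds for $\psi=(r-R)_+$, $R\ge0$.

\subsection{The Bogomol'nyi operator}
Let $B_fg=\frac1r\int_0^r\Re(\overline fg)r'dr'$, so that $\D_u=\partial_r-\frac mr+\frac12B_uu$. Define
\[
L_uf=\D_uf+uB_uf,\qquad L_u^*f=\D_u^*f+u\int_r^\infty\Re(\overline uf)dr',\qquad\D_u^*=-\partial_r-\frac{1+a_u}r.
\]
The operators $L_u$ and $L_u^*$ are adjoint for $(\cdot,\cdot)_r$, and \eqref{CSS} is equivalent to $i\partial_tu=L_u^*\D_uu$ \cite[Proposition 3.1]{KK1}. From $\Lambda Q=(1+a_Q)Q$ and $\frac12\int_r^\infty Q^2r'dr'=a_Q+m+2$ we get
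\begin{equation}\label{Lstar}
L_Q^*(rQ)=2kQ,\qquad L_Q^*(irQ)=-2i\Lambda Q.
\end{equation}
For a soliton $q=Q_{\lambda,\gamma}$,
\begin{equation}\label{expand}
\D_{q+\eps}(q+\eps)=L_q\eps+N_q(\eps),\qquad N_q(\eps)=\eps B_q\eps+\tfrac12(q+\eps)B_\eps\eps.
\end{equation}
By Cauchy--Schwarz and $r'\le r$,
\begin{equation}\label{tri}
\|f_3B_{f_1}f_2\|\lesssim\|f_j/r\|\prod_{i\ne j}\|f_i\|\qquad\text{for each }j\in\{1,2,3\}.
\end{equation}
Thus, for solitons $q,\tilde q$ and for $\eps,\tilde\eps$ in a bounded subset of $H^1_m$,
\begin{equation}\label{lip}
\begin{gathered}
\|L_qf\|\lesssim\|f\|_{\dot H^1},\qquad\|(L_q-L_{\tilde q})f\|\lesssim\|q-\tilde q\|\|f\|_{\dot H^1},\\
\|N_q(\eps)-N_{\tilde q}(\tilde\eps)\|\lesssim\|q-\tilde q\|+\|\eps-\tilde\eps\|.
\end{gathered}
\end{equation}
In the last estimate, every term retains a factor $\eps$ or $\tilde\eps$, which takes the weight $1/r$. Likewise, $L_{q+\eps}-L_q$ is uniformly bounded on $L^2$, and it is Lipschitz in $(q,\eps)\in L^2\times H^1_m$ for the operator norm.

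\begin{lem}[Decoupling]\label{lem:dec}
Let $u_n=q_n+z+\xi_n$, where $z\in H^1_m$, the $q_n$ are solitons whose scales tend to $0$, and $\xi_n$ is bounded in $H^1_m$ with $\|\xi_n\|\to0$. Then
\[
\D_{u_n}u_n=\widetilde\D z+L_{q_n}\xi_n+o_{L^2}(1),\qquad L_{q_n}\xi_n\rightharpoonup0\text{ in }L^2.
\]
\end{lem}

\begin{proof}
The sequence $L_{q_n}\xi_n$ is bounded in $L^2$ and tends to $0$ in distributions on $(0,\infty)$. For the first claim we may take $\xi_n=0$, by \eqref{expand} and \eqref{lip}. Then
\[
\D_{u_n}u_n=\partial_rz-\frac{a_{u_n}}rz-\frac{a_{u_n}-a_{q_n}}rq_n.
\]
Here $a_{u_n}\to-m-2+A_\theta[z]$ pointwise and boundedly. Also $|a_{u_n}-a_{q_n}|/r\lesssim\|z/r'\|_{L^2(r'\le r)}$, so the last term tends to $0$ as $q_n$ concentrates.
\end{proof}

\subsection{Decomposition of concentrated solutions}\label{ss:decomp}
Fix a real $\cZ_1$ and a purely imaginary $\cZ_2$ in $C_c^\infty(0,\infty)$ with
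\begin{equation}\label{Z}
(\Lambda Q,\cZ_1)_r=(iQ,\cZ_2)_r=1,\qquad(ir^2Q,\cZ_2)_r=0.
\end{equation}
When $q=Q_{\lambda,\gamma}$, write $f^\sharp=f_{\lambda,\gamma}$. The operator $L_Q$ annihilates $\Lambda Q$ and $iQ$, and its coercivity \cite[Lemma 3.9]{KK1} gives
\begin{equation}\label{coer}
\|f\|_{\dot H^1}\lesssim\|L_qf\|+\lambda^{-1}\sum_{j=1,2}|(f,\cZ_j^\sharp)_r|.
\end{equation}
We also use the following result, which combines the variational lemma and the nonlinear coercivity of energy in \cite[Section 4]{KKO2}.

\begin{prop}[Kim--Kwon--Oh]\label{prop:KKO}
For each $K>0$ there are $c,C>0$ with the following property. If $0\ne u\in H^1_m$, $M[u]\le K$, and $E[u]^{1/2}\le c\|u\|_{\dot H^1}$, then $\|u-Q_{\lambda',\gamma'}\|_{\dot H^1}\le CE[u]^{1/2}$ for some $\lambda',\gamma'$.
\end{prop}

Fix $K$. We call $u$ \emph{concentrated} if $M[u]+E[u]\le K$ and $\|u\|_{\dot H^1}>C_*$, where $C_*=C_*(m,K)$ is large. From now on, implicit constants may depend on $m$ and $K$, but not on $C_*$.

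Suppose that $\|u-Q_{\lambda',\gamma'}\|_{H^1}\lesssim1$ with $\lambda'$ small, as is the case for concentrated $u$. After rescaling, $u$ is $O(\lambda')$-close to $Q$ in $\dot H^1$. The implicit function theorem gives a locally unique pair $(\lambda,\gamma)$ with
\begin{equation}\label{close}
|\lambda/\lambda'-1|+|\gamma-\gamma'|\lesssim\lambda'
\end{equation}
such that
\begin{equation}\label{decomp}
u=q+\eps,\qquad q=Q_{\lambda,\gamma},\qquad(\eps,\cZ_1^\sharp)_r=(\eps,\cZ_2^\sharp)_r=0,\qquad\|\eps\|_{H^1}\lesssim1.
\end{equation}
Note that $\eps$ is not rescaled, and that $\lambda\sim\|u\|_{\dot H^1}^{-1}$ is small. Any two admissible pairs $(\lambda',\gamma')$ are close, so $(\lambda,\gamma)$ is determined by $u$ and is continuous in $u\in H^1_m$. Along a solution it is $C^1$ in time, because $u\in C^1_tH^{-1}$. We always take a continuous real lift of $\gamma$.

\section{Linearization and local smoothing}\label{s:lin}

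\subsection{The equation for the Bogomol'nyi derivative}
Let $A_u=\D_u-\frac1r$. Since $\partial_ra_u=-\frac r2|u|^2$,
\[
A_u^*A_u=\D_u\D_u^*-|u|^2=-\partial_{rr}-\frac1r\partial_r+\frac{(1+a_u)^2}{r^2}-\frac12|u|^2.
\]
The next identity is from \cite{KKO1}. We check it at our level of regularity.

\begin{lem}[Conjugation identity]\label{lem:conj}
If $u$ is an $H^1_m$-solution, then $w=\D_uu\in C_tL^2$ solves
\[
i\partial_tw=(A_u^*A_u+V)w,\qquad V=\int_r^\infty\Re(\overline uw)dr',
\]
in the sense of Duhamel's formula for $\Delta_k$.
\end{lem}

\begin{proof}
On $r>0$ we have $u\in C_tH^1_{\rm loc}\cap C^1_tH^{-1}_{\rm loc}$ and $a_u\in C_tH^2_{\rm loc}\cap C_t^1L^2_{\rm loc}$. Using $i\partial_tu=\D_u^*w+Vu$ and \eqref{at}, we may therefore compute in distributions:
\[
i\partial_tw=\D_u(\D_u^*w+Vu)-i\Im(\overline uw)u=\D_u\D_u^*w+Vw-|u|^2w.
\]
The potential $A_u^*A_u+V+\Delta_k$ is bounded, locally uniformly in time. As $C_c^\infty(0,\infty)$ is dense in the domain $H^2_k$ of $\Delta_k$ \cite[Lemma A.5]{KK1}, the equation holds in the dual of $H^2_k$. Duhamel's formula follows.
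\end{proof}

For $q=Q_{\lambda,\gamma}$, the identity $(1+a_Q)^2=k^2-\frac12r^2Q^2$ gives
\[
\cH_\lambda:=A_q^*A_q=-\Delta_k-Q_\lambda^2\ge0.
\]
Write $\cH=\cH_1$. Its normalized zero mode is
\[
\varphi=rQ/\nu,\qquad\nu=\|rQ\|,\qquad0<\varphi\lesssim\br r^{-2}.
\]
We have $\Lambda\varphi=(2+a_Q)\varphi$ and $\br{\Lambda\varphi,\varphi}=0$. Although $r\varphi\notin L^2$ when $m=1$, the function
\[
\tilde\varphi:=(\Lambda+m)\varphi=\frac{2k}{1+r^{2k}}\varphi
\]
always satisfies $r\tilde\varphi\in L^2$. Since $\lambda\partial_\lambda(\lambda^{-m}\varphi_\lambda)=-\lambda^{-m}\tilde\varphi_\lambda$, it follows that
\begin{equation}\label{tail}
\big\|r\big(\varphi_{\lambda'}-(\lambda'/\lambda)^m\varphi_\lambda\big)\big\|\lesssim|\lambda-\lambda'|\qquad\text{for }\lambda\sim\lambda'.
\end{equation}

\subsection{A resolvent estimate}
Let $\|f\|_X=\|\br r^{1/4}f/r\|$ and $\|g\|_Y=\|\br r^{1/4}rg\|$. The functional $\br{\cdot,\varphi}$ is bounded on $X$.

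\begin{lem}\label{lem:res}
Uniformly for $\Re\kappa>0$, $\Im\kappa>0$, and $f\in H^2_k$,
\[
\|f\|_X\lesssim\|(\cH-\kappa^2)f\|_Y+|\br{f,\varphi}|.
\]
\end{lem}

\begin{proof}
With respect to $r'dr'$, the kernel of $R_\kappa=(-\Delta_k-\kappa^2)^{-1}$ is $\frac{i\pi}2J_k(\kappa r_<)H_k^{(1)}(\kappa r_>)$, where $r_<=\min(r,r')$ and $r_>=\max(r,r')$. It extends continuously to $\kappa$ in the closed first quadrant, with value $\frac1{2k}(r_</r_>)^k$ at $\kappa=0$. In this quadrant, the standard bounds
\[
|J_k(x)|\lesssim|x|^k(1+|x|)^{-k-\frac12}e^{\Im x},\qquad|H^{(1)}_k(x)|\lesssim|x|^{-k}(1+|x|)^{k-\frac12}e^{-\Im x}
\]
give
\[
|R_\kappa(r,r')|\lesssim(r_</r_>)^{1/2}(1+|\kappa|r_<)^{-1}.
\]
Identify $X$ and $Y$ with $L^2(dr/r)$ through $f\mapsto\br r^{1/4}f$ and $g\mapsto\br r^{1/4}r^2g$. The kernel of $R_\kappa:Y\to X$ is then $O((r_</r_>)^{1/4})$, so this operator is uniformly bounded by Schur's test. The kernel of $\mathcal K_\kappa=R_\kappa Q^2:X\to X$ is dominated by $(r_</r_>)^{1/4}r'^2Q^2(r')$, which is square integrable. By dominated convergence, $\mathcal K_\kappa$ is a continuous family of Hilbert--Schmidt operators, and it tends to $0$ as $|\kappa|\to\infty$.

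We have $(1-\mathcal K_\kappa)f=R_\kappa(\cH-\kappa^2)f$. If the lemma fails, there are $f_n$ and $\kappa_n$ with $\|f_n\|_X=1$, $(1-\mathcal K_{\kappa_n})f_n\to0$, and $\br{f_n,\varphi}\to0$. Then $\kappa_n$ is bounded. By compactness, there are $\kappa$ in the closed quadrant and $0\ne f\in X$ with $f=\mathcal K_\kappa f$ and $\br{f,\varphi}=0$. This $f$ solves the ODE $\cH f=\kappa^2f$. Since $f/r\in L^2$, it is a multiple of the solution that behaves like $r^k$ at the origin.

If $\kappa=0$, then $f\in\mathbb C\varphi$, so $f=0$. If $\Im\kappa>0$, then $f=R_\kappa Q^2f\in H^2_k$ and $\kappa^2\notin[0,\infty)$, so $f=0$ because $\cH\ge0$. If $\kappa>0$, the kernel formula gives $r^{1/2}f=ce^{i\kappa r}+o(1)$ as $r\to\infty$. But the regular solution is real, and hence asymptotic to $c'r^{-1/2}\cos(\kappa r+\vartheta)$ with $c'\ne0$. Again $f=0$. Each case is a contradiction.
\end{proof}

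\subsection{Local smoothing}
Given a continuous scale $\lambda(t)$ on a compact interval $J$, define
\[
\|G\|_{\cN(J)}=\inf_{G=G_1+G_2}\Big(\|G_1\|_{L^1_JL^2}+\|\br y^{1/4}rG_2\|_{L^2_JL^2}\Big).
\]
Then
\begin{equation}\label{dual}
\int_J|\br{G,f}|\,dt\le\|G\|_{\cN(J)}\big(\|f\|_{L^\infty_JL^2}+\|f/r\|_{L^2_JL^2}\big).
\end{equation}

\begin{prop}[Local smoothing]\label{prop:smooth}
There is $c_0>0$ with the following property. Suppose that $\max_J\lambda\le(1+c_0)\min_J\lambda$, and that $v\in C_JL^2$ solves $i\partial_tv=\cH_{\lambda(t)}v+G$ with $G\in L^1_JL^2$. Then $v/r\in L^2_JL^2$ and
\[
\|v/r\|_{L^2_JL^2}\lesssim\|v\|_{L^\infty_JL^2}+\|G\|_{\cN(J)}+\|\lambda^{-1}\br{v,\varphi_\lambda}\|_{L^2_J},
\]
with a constant depending only on $m$.
\end{prop}

\begin{proof}
We begin with the free flow. Let $\hat f$ be the Hankel transform of order $k$, so that $e^{it\Delta_k}f=\int_0^\infty e^{-it\kappa^2}J_k(\kappa r)\hat f\kappa\,d\kappa$. We have $\int_0^\infty J_k^2\,dx/x<\infty$. Also $\hat\varphi=\kappa^{-2}\widehat{Q^2\varphi}$ is bounded, because $|J_k(x)|\lesssim x^2$ for $k\ge2$. Plancherel's theorem in $t$ therefore gives
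\begin{equation}\label{free}
\|r^{-1}e^{it\Delta_k}f\|_{L^2_\R L^2}+\|\br{e^{it\Delta_k}f,\varphi}\|_{L^2_\R}\lesssim\|f\|.
\end{equation}
Together with Duhamel's formula, this shows that $v/r\in L^2_JL^2$.

Assume next that $\lambda\equiv1$. Write $J=[t_0,t_1]$ and $G=G_1+G_2$, extended by zero. Let $f_0$ vanish for $t<t_0$ and solve
\[
(i\partial_t+\Delta_k)f_0=G_1+i\delta_{t=t_0}v(t_0)-i\delta_{t=t_1}v(t_1).
\]
By \eqref{free} and Minkowski's inequality,
\[
\|f_0/r\|_{L^2_\R L^2}+\|\br{f_0,\varphi}\|_{L^2_\R}\lesssim\|v\|_{L^\infty_JL^2}+\|G_1\|_{L^1_JL^2}.
\]
The function $f=\mathbf 1_Jv-f_0$ is bounded in $L^2$, vanishes for $t<t_0$, and solves $(i\partial_t-\cH)f=G_2-Q^2f_0$. Apply Lemma \ref{lem:res} to the Fourier transform in time of $e^{-\varepsilon(t-t_0)}f$, use Plancherel's theorem, and let $\varepsilon\to0^+$. We get
\[
\|f\|_{L^2_\R X}\lesssim\|G_2\|_{L^2_JY}+\|f_0/r\|_{L^2_\R L^2}+\|\br{f_0,\varphi}\|_{L^2_\R}+\|\br{v,\varphi}\|_{L^2_J}.
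\]
This proves the estimate when $\lambda\equiv1$.

In general, rescale so that $\min_J\lambda=1$. Then $\|(Q_\lambda^2-Q^2)v\|_Y\lesssim c_0\|v/r\|$, and \eqref{tail} gives $|\br{v,\varphi}|\lesssim|\br{v,\varphi_\lambda}|+c_0\|v/r\|$. For small $c_0$, both errors are absorbed by the left side.
\end{proof}

The potentials that we meet will be bounded by
\[
\omega_\lambda:=1+\lambda^{-1}\br y^{-2}.
\]

\begin{lem}[Source terms]\label{lem:source}
If $\lambda(t)\sim\lambda_0\le1$ on $J$ and $|G|\lesssim\omega_\lambda|f|+g(t)\varphi_\lambda$, then
\[
\|G\|_{\cN(J)}\lesssim\lambda_0^{7/8}\big(\|f/r\|_{L^2_JL^2}+\|g\|_{L^2_J}\big)+\|f\|_{L^1_JL^2}+\lambda_0^{1/2}\|g\|_{L^1_J}.
\]
\end{lem}

\begin{proof}
Let $G_2$ be the restriction of $G$ to $y\le\lambda^{-1/2}$. On that region, $\br y^{1/4}r^2\omega_\lambda\lesssim\lambda^{7/8}$, and $\br y^{1/4}r\varphi_\lambda$ has $L^2$ norm $O(\lambda^{7/8})$. On the complement, $\omega_\lambda\lesssim1$, and $\varphi_\lambda$ has $L^2$ norm $O(\lambda^{1/2})$.
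\end{proof}

\section{Modulation analysis}\label{s:mod}

In this section, $u$ is a solution that is concentrated on the time interval under consideration.

\subsection{Choice of modulation parameters}
In addition to \eqref{decomp}, we decompose
\[
w=\D_uu=\beta\varphi_\lambda+v,\qquad\beta=\br{w,\varphi_\lambda},\qquad h(t):=\|v(t)/r\|.
\]
Then $|\beta|^2+\|v\|^2=2E[u]\lesssim1$. By Lemma \ref{lem:conj} and \eqref{free}, $\beta$ is $C^1$ and $h\in L^2_{\rm loc}$. Define the complex parameters
\begin{equation}\label{param}
\zeta=\lambda e^{i\gamma/k},\qquad\sigma=\frac{2e^{-i\gamma}\beta}{\nu\lambda},\qquad p=-i\sigma\zeta=-\frac{2i}\nu e^{-im\gamma/k}\beta.
\end{equation}
Note that $\beta\varphi_\lambda=\frac\sigma2rq$ and $|p|\sim|\beta|$. Finally, define $\mu$ by
\begin{equation}\label{zeta}
\zeta_t=p+\mu\zeta,\qquad\text{that is,}\qquad\frac{\lambda_t}\lambda=\Im\sigma+\Re\mu,\quad\frac{\gamma_t}k=-\Re\sigma+\Im\mu.
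\end{equation}

\subsection{Estimates of the potential}
By Lemma \ref{lem:conj}, $i\partial_tw=(\cH_\lambda+W)w$, where
\begin{equation}\label{W}
\begin{gathered}
W=\frac{(2+2a_q+\alpha)\alpha}{r^2}-\Re(\overline q\eps)-\frac12|\eps|^2+V,\\
\alpha=a_u-a_q=-\int_0^r\Big(\Re(\overline q\eps)+\frac12|\eps|^2\Big)r'dr'.
\end{gathered}
\end{equation}
Observe that $|\alpha|+|\alpha/r|\lesssim1$.

\begin{lem}\label{lem:W}
We have
\begin{gather}
|W|\lesssim\omega_\lambda,\qquad|\br{Wv,\varphi_\lambda}|\lesssim1+h,\label{Wcrude}\\
|\br{Wv,\varphi_\lambda}|\lesssim|\beta|h+\lambda(1+h^2).\label{Wfine}
\end{gather}
\end{lem}

\begin{proof}
Set $n=1+\|w/r\|\lesssim1+h+|\beta|/\lambda$. Split $V=V_q+V_\eps$ according to $u=q+\eps$. Since $Q\lesssim r\br r^{-4}$, we have $|q|+r^{-2}\int_0^r|q|r'dr'\lesssim\lambda^{-1}\br y^{-2}$. Together with Cauchy--Schwarz, this gives
\begin{equation}\label{Wparts}
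\begin{gathered}
|W-V|(r)\lesssim\omega_\lambda\sup_{(0,r]}|\eps|,\qquad|V_q|\lesssim\min(\lambda^{-1},n)\br y^{-2},\\
|V_\eps|\lesssim1,\qquad|V_\eps(r)-V_\eps(0)|\lesssim nr.
\end{gathered}
\end{equation}
Thus $|W|\lesssim\omega_\lambda$. The second bound in \eqref{Wcrude} follows from $\|\lambda^{-1}\br y^{-2}r\varphi_\lambda\|\lesssim1$.

For \eqref{Wfine}, we claim that
\begin{equation}\label{epsfine}
|\eps(r)|\lesssim n\lambda\br y.
\end{equation}
Let $R\ge R_0\lambda$, where $R_0$ is a large constant and the $\cZ_j$ are supported in $(0,R_0)$. Define $\tilde\eps=\eps$ for $r\le R$ and $\tilde\eps=\eps(R)q/q(R)$ for $r>R$. Then $\tilde\eps$ satisfies the orthogonality conditions in \eqref{decomp}. On $r>R$, we have $L_q\tilde\eps=qB_q\tilde\eps$, whose $L^2$ norm there is $O(R_0^{-2}\|\tilde\eps/r\|)$. On $r\le R$, we have $L_q\tilde\eps=w-N_q(\mathbf 1_{r\le R}\eps)$. For large $R_0$, \eqref{coer} and \eqref{tri} give
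\[
\|\tilde\eps\|_{\dot H^1}\lesssim\|w\|_{L^2(r\le R)}+\|\eps\|_{L^2(r\le R)}\lesssim nR.
\]
Taking $R=\max(r,R_0\lambda)$ proves \eqref{epsfine}.

Since $v\perp\varphi_\lambda$, we may replace $W$ by $W-V_\eps(0)$ in \eqref{Wfine}. By \eqref{Wparts} and \eqref{epsfine}, this function is $O(n(\lambda\br y+\br y^{-1}))$ for $r\le1$, and $O(1)$ for $r\ge1$. Hence
\[
|\br{Wv,\varphi_\lambda}|\lesssim nh\big\|(\lambda\br y+\br y^{-1})r\varphi_\lambda\big\|_{L^2(r\le1)}+\|\varphi_\lambda\|_{L^2(r\ge1)}\lesssim\lambda(nh+1).\qedhere
\]
\end{proof}

\subsection{Modulation estimates}

\begin{lem}\label{lem:mod}
We have
\begin{gather}
|\mu|\lesssim\min(1+h,\lambda^{-1}),\qquad|\zeta_t|+\|\partial_t\eps\|_{H^{-1}}\lesssim1,\label{mu}\\
|p_t|\lesssim|p|(1+h)+\lambda(1+h^2).\label{pt}
\end{gather}
In particular, $\|\eps(t)-\eps(t')\|\lesssim|t-t'|^{1/2}$.
\end{lem}

\begin{proof}
By \eqref{Lstar}, $-iL_q^*(\frac\sigma2rq)=-\Im\sigma\,\Lambda q-k\Re\sigma\,iq$. Also $\partial_tq=-\frac{\lambda_t}\lambda\Lambda q+\gamma_tiq$. Thus \eqref{zeta} yields
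\begin{equation}\label{epseq}
\partial_t\eps=\Re\mu\,\Lambda q-k\Im\mu\,iq-iL_q^*v-i(L_u-L_q)^*w.
\end{equation}
Differentiating the orthogonality conditions, we obtain for $j=1,2$
\begin{equation}\label{system}
\begin{aligned}
(\Re\mu\,\Lambda Q-k\Im\mu\,iQ,\cZ_j)_r={}&-(v,L_qi\cZ_j^\sharp)_r-(w,(L_u-L_q)i\cZ_j^\sharp)_r\\
&+(\Im\sigma+\Re\mu)(\eps,\Lambda\cZ_j^\sharp)_r\\
&+k(\Re\sigma-\Im\mu)(\eps,i\cZ_j^\sharp)_r.
\end{aligned}
\end{equation}
The left sides are $\Re\mu$ and $-k\Im\mu$. Since $\br rL_Qi\cZ_j\in L^2$, the first term on the right is $O(\min(h,\lambda^{-1}))$. The second is $O(1)$. The two pairings with $\eps$ are $O(\lambda\|\eps/r\|)=O(\lambda)$, while $|\sigma|\lesssim\lambda^{-1}$. As $\lambda$ is small, the bound on $\mu$ follows, and with it the bound on $\zeta_t$. We bound \eqref{epseq} in $H^{-1}$ using \eqref{lip} and $\|rq\|+\|r\Lambda q\|\lesssim\lambda$. The H\"older estimate follows from $\|f\|^2\le\|f\|_{H^1}\|f\|_{H^{-1}}$.

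Next, $\cH_\lambda\varphi_\lambda=0$ and $\br{\Lambda\varphi,\varphi}=\br{v,\varphi_\lambda}=0$ give
\begin{equation}\label{betat}
\beta_t=-i\beta\br{W\varphi_\lambda,\varphi_\lambda}-i\br{Wv,\varphi_\lambda}-\frac{\lambda_t}\lambda\br{v,\tilde\varphi_\lambda}.
\end{equation}
To compute the first term, note that $W-V=A_u^*A_u-A_q^*A_q$, with $A_q\varphi_\lambda=0$ and $A_u\varphi_\lambda=-\frac\alpha r\varphi_\lambda$. Moreover, $w=\frac\sigma2rq+v$ gives
\[
V=\Re\sigma\,(a_q+m+2)+\widetilde V,\qquad\widetilde V=\int_r^\infty\Re(\overline qv+\overline\eps w)dr'.
\]
Since $\br{(a_Q+2)\varphi,\varphi}=0$, we find
\[
\br{W\varphi_\lambda,\varphi_\lambda}=m\Re\sigma+\Theta,\qquad\Theta=\|\tfrac\alpha r\varphi_\lambda\|^2+\br{\widetilde V\varphi_\lambda,\varphi_\lambda}=O(1+h).
\]
When we differentiate the last expression in \eqref{param}, the term $m\Re\sigma$ cancels against $\frac mk\gamma_t$ by \eqref{zeta}. What remains is
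\begin{equation}\label{peq}
p_t=-i(\Theta+m\Im\mu)p-\frac2\nu e^{-im\gamma/k}\Big(\br{Wv,\varphi_\lambda}-i\frac{\lambda_t}\lambda\br{v,\tilde\varphi_\lambda}\Big).
\end{equation}
Now \eqref{pt} follows from \eqref{Wfine}, $|\br{v,\tilde\varphi_\lambda}|\lesssim\lambda h$, and $|\lambda_t|\lesssim|p|+\lambda(1+h)$.
\end{proof}

\subsection{Control of $v$}
The remainder solves
\begin{equation}\label{veq}
i\partial_tv=\cH_\lambda v+G,\qquad G=Wv+\beta W\varphi_\lambda-i\beta_t\varphi_\lambda+i\beta\frac{\lambda_t}\lambda(\Lambda\varphi)_\lambda.
\end{equation}
By \eqref{Wcrude}, \eqref{mu}, and \eqref{betat},
\[
|G|\lesssim\omega_\lambda|v|+(1+h+|p|/\lambda)\varphi_\lambda.
\]
Suppose that $\lambda\sim\lambda_0$ on $J$ and $\int_J(1+|p|/\lambda)\lesssim1$. Then $\|p/\lambda\|_{L^2_J}\lesssim\lambda_0^{-1/2}$, and Lemma \ref{lem:source} gives
\begin{equation}\label{Gest}
\|G\|_{\cN(J)}\lesssim|J|+\lambda_0^{3/8}(1+\|h\|_{L^2_J}).
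\end{equation}

\begin{lem}\label{lem:h}
On every compact interval $J$ where $u$ is concentrated,
\[
\int_Jh^2\,dt\lesssim1+\int_J\Big(1+\frac{|p|}\lambda\Big)dt.
\]
\end{lem}

\begin{proof}
By subdivision, it suffices to prove $\|h\|_{L^2_J}\lesssim1$ when $\int_J(1+|p|/\lambda)\le c_1$ for a small constant $c_1$. Let $J'$ be the largest initial subinterval on which $\max\lambda\le(1+c_0)\min\lambda$. Since $v\perp\varphi_\lambda$, Proposition \ref{prop:smooth} and \eqref{Gest} give $\|h\|_{L^2_{J'}}\lesssim1+\lambda_0^{3/8}\|h\|_{L^2_{J'}}$. As $C_*$ is large, we get $\|h\|_{L^2_{J'}}\lesssim1$. By \eqref{zeta} and \eqref{mu}, $\int_{J'}|\lambda_t|/\lambda\lesssim c_1^{1/2}$. For small $c_1$, this forces $J'=J$.
\end{proof}

\subsection{The main bootstrap lemma}

\begin{lem}[Motion along a line]\label{lem:line}
There is $T_0=T_0(m,K)>0$ with the following property. Let $u$ be concentrated on an interval $J\ni t_0$, and let $\zeta_0=\zeta(t_0)$ and $p_0=p(t_0)$. Assume that $p_0\ne0$ and $T:=|J|+|\zeta_0/p_0|\le T_0$. Then, for all $t,t'\in J$,
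\begin{gather}
|p(t)-p_0|\lesssim T^{1/2}|p_0|,\label{line1}\\
|\zeta(t)-\zeta_0-p_0(t-t_0)|\lesssim T^{1/2}\big(|\zeta_0|+|p_0||t-t_0|\big),\label{line2}\\
|\gamma(t)-\gamma(t')|\le\tfrac52k\pi.\label{line3}
\end{gather}
\end{lem}

\begin{proof}
Let $J'\ni t_0$ be a compact subinterval on which
\begin{equation}\label{boot}
\int_{J'}|\mu|\,dt+\sup_{J'}|p/p_0-1|\le\tfrac1{10}.
\end{equation}
Set $\tilde\zeta=\zeta\exp(-\int_{t_0}^t\mu)$. Then $\tilde\zeta_t=p\exp(-\int_{t_0}^t\mu)$, so $|\tilde\zeta_t/p_0-1|\le\frac14$. Let $t_*$ minimize $|\tilde\zeta|$ on $J'$. We have $\frac34|p_0||t-t_*|\le|\tilde\zeta(t)-\tilde\zeta(t_*)|\le2|\tilde\zeta(t)|$, and therefore
\[
\lambda(t)\sim|p_0|\tau(t),\qquad\tau(t):=|\tilde\zeta(t_*)/p_0|+|t-t_*|\le T.
\]
For $j\ge0$, the subset of $J'$ where $2^{-j-1}T<\tau\le2^{-j}T$ consists of at most two intervals, of length $O(2^{-j}T)$. On each of them, $\int(1+|p|/\lambda)\lesssim1$, so $\int h^2\lesssim1$ by Lemma \ref{lem:h}. Using Cauchy--Schwarz and summing in $j$, we get
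\[
\int_{J'}(1+h)\,dt\lesssim T^{1/2},\qquad\int_{J'}\lambda(1+h^2)\,dt\lesssim|p_0|T.
\]
By Lemma \ref{lem:mod}, the left side of \eqref{boot} is $O(T^{1/2})$. For small $T_0$, a continuity argument extends this bound to $J$.

This proves \eqref{line1}, and also $|\zeta/\tilde\zeta-1|+|\tilde\zeta_t/p_0-1|\lesssim T^{1/2}$, which implies \eqref{line2}. Finally, the curve $\tilde\zeta/p_0$ avoids the origin and has strictly increasing real part. It meets the imaginary axis at most once, so its argument ranges over an interval of length at most $2\pi$. This gives \eqref{line3}.
\end{proof}

It is convenient to write $Q[\zeta]=(\zeta/|\zeta|)^kQ_{|\zeta|}$, so that $q=Q[\zeta]$. We have $\|Q[\zeta]-Q[\zeta']\|\lesssim|\zeta/\zeta'-1|$. If $p_*=-\ell e^{i\gamma^*/k}$, then
\begin{equation}\label{twosides}
Q[p_*t]=Q_{\ell|t|,\gamma^*}\quad(t<0),\qquad Q[p_*t]=Q_{\ell t,\gamma^*+k\pi}\quad(t>0).
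\end{equation}

\section{Rigidity of finite-energy blow-up}\label{s:rigid}

We prove Theorem \ref{thm:rigid}. Let $u$ blow up at $0^-$. Then $u$ is concentrated for $t$ near $0$, and $\lambda(t)\to0$. In this section, constants may depend on $u$.

\subsection{The blow-up rate}
Suppose that $|p|/\lambda$ were bounded near $0$. Then $h$ would be square integrable up to $0$, by Lemma \ref{lem:h}. By \eqref{zeta} and \eqref{mu}, $\lambda_t/\lambda$ would be integrable, contradicting $\lambda\to0$. Hence there are $t_n\to0^-$ with $p(t_n)\neq0$ and $\lambda(t_n)/|p(t_n)|\to0$.

Apply \eqref{line1} on $[t_n,0)$ with $t_0=t_n$. It shows that $p(t)$ has a nonzero limit $p_*$. Next apply \eqref{line2} on $[t,0)$ with $t_0=t_n$, and let $n\to\infty$. We get
\begin{equation}\label{rate}
\zeta(t)=p_*t\,(1+O(|t|^{1/2})).
\end{equation}
Thus $\lambda$ and $\gamma$ have the stated asymptotics, with $p_*=-\ell e^{i\gamma^*/k}$. By Lemma \ref{lem:mod}, $\eps(t)$ has an $L^2$ limit $z^*$, and $\|\eps(t)-z^*\|\lesssim|t|^{1/2}$. By \eqref{decomp}, $z^*\in H^1_m$. This proves \eqref{data} with its rate, and the formula for $M[u]$ follows.

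On the intervals $I_t=[t,t/2]$, Lemma \ref{lem:h} and \eqref{Gest} now give
\begin{equation}\label{dyadic}
\|h\|_{L^2_{I_t}}\lesssim1,\qquad\|G\|_{\cN(I_t)}\lesssim|t|^{3/8}.
\end{equation}

\subsection{Strong convergence of the radiation}

\begin{lem}\label{lem:strong}
We have $v(t)\to\widetilde\D z^*$ in $L^2$ as $t\to0^-$.
\end{lem}

\begin{proof}
Weak convergence follows from Lemma \ref{lem:dec} and $\varphi_\lambda\rightharpoonup0$. It remains to show that $v(t)$ has a strong limit. Define the unitary operators
\[
\cU(t)f=e^{ir^2/4t}\big(e^{-is\cH}f\big)_{\ell|t|},\qquad s=\frac1{\ell^2|t|}.
\]
By pseudoconformal invariance of the free equation, $i\partial_t\cU f=\cH_{\ell|t|}\cU f$.

Let $f\perp\varphi$. Then $e^{-is\cH}f\perp\varphi$ for all $s$. Proposition \ref{prop:smooth} with $\lambda\equiv1$ and a change of variables give
\[
\|r^{-1}\cU f\|_{L^2_{(-\infty,0)}L^2}\lesssim\|f\|.
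\]
Hence $rQ_{\ell|t|}^2\,\cU f\in L^2_tL^2$. By Duhamel's formula and the dual of \eqref{free}, $\cU(t)f$ converges in $L^2$ as $t\to0^-$. Moreover, \eqref{veq} gives
\[
i\partial_t\br{v,\cU f}=\br{G+(Q_{\ell|t|}^2-Q_\lambda^2)v,\,\cU f}.
\]
By \eqref{rate}, $|Q_{\ell|t|}^2-Q_\lambda^2|\lesssim|t|^{1/2}Q_\lambda^2$. So \eqref{dual} and \eqref{dyadic} bound the $L^1(I_t)$ norm of the right side by $C|t|^{3/8}\|f\|$. This is summable over dyadic $t$. Taking the supremum over unit $f\perp\varphi$, we see that the component of $\cU(t)^{-1}v(t)$ orthogonal to $\varphi$ converges in $L^2$ to some $f_*\perp\varphi$. The remaining component has coefficient
\[
\br{v,\cU\varphi}=\br{v,\,e^{ir^2/4t}\varphi_{\ell|t|}-\varphi_\lambda}\to0.
\]
Therefore $v(t)=\cU(t)f_*+o_{L^2}(1)$, which converges.
\end{proof}

Since $2E[u]=|\beta|^2+\|v\|^2$ and $|\beta|\to\nu\ell/2$, the formula for $E[u]$ follows.

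It remains to prove \eqref{H1conv}. Let $\xi_1=\eps-z^*$ and $\xi_2=(e^{ir^2/4t}-1)q$. Both tend to $0$ in $L^2$. Both are bounded in $H^1_m$, since $|\partial_r\xi_2|+|\xi_2/r|\lesssim r|q|/|t|$. Lemmas \ref{lem:dec} and \ref{lem:strong} give $L_q\xi_1=\frac\sigma2rq+o_{L^2}(1)$. Lemma \ref{lem:dec} with $z=0$, applied to $e^{ir^2/4t}q$, gives
\[
L_q\xi_2=\frac{ir}{2t}e^{ir^2/4t}q+o_{L^2}(1)=\frac\sigma2rq+o_{L^2}(1),
\]
where we used $t\sigma=itp/\zeta\to i$. Furthermore, $\lambda^{-1}(\xi_1,\cZ_j^\sharp)_r=-\lambda^{-1}(z^*,\cZ_j^\sharp)_r\to0$ because $z^*/r\in L^2$. By \eqref{Z} and Taylor's formula, $\lambda^{-1}(\xi_2,\cZ_j^\sharp)_r=O(\lambda)$. Now \eqref{coer} yields $\|\xi_1-\xi_2\|_{\dot H^1}\to0$. This completes the proof of Theorem \ref{thm:rigid}.\qed

\section{Existence and instability}\label{s:exist}

Here we use Theorem \ref{thm:uniq} to identify limits. Its proof in Section \ref{s:uniq} does not rely on this section.

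\subsection{A compactness lemma}

\begin{lem}\label{lem:limit}
There is $T_1=T_1(m,K)>0$ with the following property. Let $u_n$ be maximal solutions that are concentrated at times $t_n\to0$. Assume that
\[
\zeta_n(t_n)\to0,\qquad p_n(t_n)\to p_*=-\ell e^{i\gamma^*/k}\ne0,\qquad\eps_n(t_n)\to z^*\text{ in }L^2.
\]
Let $J_n$ be the intersection of $[-T_1,T_1]$ with the lifespan of $u_n$.
\begin{enumerate}
\item For large $n$, $u_n$ is concentrated on $J_n$, and Lemma \ref{lem:line} applies there with $t_0=t_n$. Uniformly on $J_n$,
\begin{equation}\label{limit}
|\zeta_n(t)-p_*t|\le C\ell|t|^{3/2}+o(1),\qquad\|\eps_n(t)-z^*\|\le C|t|^{1/2}+o(1).
\end{equation}
Any blow-up times of $u_n$ that lie in $[-T_1,T_1]$ tend to $0$.
\item If $-T_1\in J_n$ for all $n$, then the solution $u$ with data $(\ell,\gamma^*,z^*)$ at $0^-$ exists on $[-T_1,0)$, and $u_n(t)\to u(t)$ in $L^2$ for each such $t$. If moreover $E[u_n]$ tends to the value in \eqref{ME}, the convergence holds in $H^1_m$.
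\item If $T_1\in J_n$ for all $n$, the same holds on $(0,T_1]$, with data $(\ell,\gamma^*+k\pi,z^*)$ at $0^+$.
\end{enumerate}
\end{lem}

\begin{proof}
Take $T_1<T_0/2$. On the maximal subinterval of $J_n$ around $t_n$ where $u_n$ is concentrated, \eqref{line2} and $|p_n|\lesssim1$ give $\lambda_n\lesssim T_1+o(1)$. For small $T_1$, this implies $\|u_n\|_{\dot H^1}\ge2C_*$, so the subinterval is all of $J_n$. Applying \eqref{line2} and Lemma \ref{lem:mod} between $t_n$ and $t$ gives \eqref{limit}. After decreasing $T_1$, we have
\begin{equation}\label{lower}
\lambda_n(t)\ge\tfrac12\ell|t|-o(1).
\end{equation}
The blow-up criterion now gives the last claim of (1).

For (2), \eqref{lower} shows that $u_n(-T_1)$ is bounded in $H^1_m$. Using \eqref{weight} between $t_n$ and $-T_1$, with $\psi=1-\chi(\cdot/R)$, we get
\[
\limsup_{n\to\infty}\|\psi u_n(-T_1)\|\le\|\psi z^*\|+C/R.
\]
Thus a subsequence of $u_n(-T_1)$ converges in $L^2$ to an element of $H^1_m$. Let $u$ be the solution with this value at $-T_1$. By continuous dependence in $L^2$, $u_n(t)\to u(t)$ along the subsequence, for $t\in[-T_1,0)$ in the lifespan of $u$. By \eqref{lower}, $\|u(t)\|_{\dot H^1}\lesssim(\ell|t|)^{-1}$, so $u$ exists on $[-T_1,0)$. Passing to the limit in \eqref{limit}, we find
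\[
\|u(t)-Q[p_*t]-z^*\|\lesssim|t|^{1/2}.
\]
By \eqref{twosides}, $u$ has the required data. By Theorem \ref{thm:uniq}, the whole sequence converges.

For fixed $t$, the $L^2$ convergence, the $H^1_m$ bound, and \eqref{tri} imply $u_nB_{u_n}u_n\to uB_uu$ in $L^2$. In particular, $\D_{u_n}u_n\rightharpoonup\D_uu$. Under the additional assumption, $E[u_n]\to E[u]$ by Theorem \ref{thm:rigid}, so this convergence is strong. Hence $(\partial_r-\frac mr)u_n\to(\partial_r-\frac mr)u$ in $L^2$, which is convergence in $\dot H^1$. The proof of (3) is the same.
\end{proof}

\subsection{Proofs of Theorems \ref{thm:exist} and \ref{thm:instab}}

\begin{proof}[Proof of Theorems \ref{thm:exist} and \ref{thm:instab}(1)]
Fix $(\ell,\gamma^*,z^*)$, and let $p_*=-\ell e^{i\gamma^*/k}$. Take any $K$ larger than the sum of the two values in \eqref{ME}.

We perturb in the unstable direction found by Kim and Kwon. By \cite[Lemma 3.6 and Remark 3.7]{KK1}, there is a real function $\rho$ with $L_Q\rho=\frac1{2k}rQ$ and $|\rho|\lesssim r^2Q$. This equation gives $|\partial_r\rho|\lesssim rQ$, so $\|\rho\|_{\dot H^1}<\infty$. For $\eta\ne0$, set
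\[
\lambda'=\ell|\eta|,\qquad\gamma'=\gamma^*+\operatorname{sgn}(\eta)\frac{k\pi}2,\qquad q'=Q_{\lambda',\gamma'},\qquad\xi_\eta=-k\ell^2\eta\,\chi\,\rho_{\lambda',\gamma'}.
\]
Let $u^{(\eta)}$ be the solution with
\[
u^{(\eta)}(0)=q'+z^*+\xi_\eta.
\]
As $\eta\to0$, we have $\chi(\lambda'\cdot)\rho\to\rho$ in $\dot H^1$ and $\|\chi(\lambda'\cdot)\rho\|\lesssim|\log\lambda'|^{1/2}$. Thus $\xi_\eta$ is bounded in $H^1_m$ and tends to $0$ in $L^2$. Lemma \ref{lem:dec} gives
\[
w^{(\eta)}(0)=\widetilde\D z^*-\tfrac12\ell\nu\operatorname{sgn}(\eta)e^{i\gamma'}\varphi_{\lambda'}+o_{L^2}(1).
\]
Consequently, the charge and energy of $u^{(\eta)}$ tend to the values in \eqref{ME}, and $u^{(\eta)}(0)$ is concentrated for small $\eta$. By \eqref{close} and \eqref{param},
\[
\zeta(0)=-i\eta p_*(1+o(1)),\qquad p(0)\to p_*,\qquad\eps(0)\to z^*\text{ in }L^2.
\]
So Lemma \ref{lem:limit} applies along any sequence $\eta\to0$, with $t_n=0$. Using \eqref{line2} between $0$ and $t$, we get
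\[
\zeta(t)=p_*(t-i\eta)\big(1+O(|t|^{1/2})+o(1)\big)
\]
for $|t|\le T_1$ in the lifespan. If $T_1(m,K)$ is small enough, this gives $\lambda\ge\frac12\ell|\eta|$. Hence $u^{(\eta)}$ exists on $[-T_1,T_1]$.

Parts (2) and (3) of Lemma \ref{lem:limit} now produce $u$ and $u^+$, together with the convergence in $H^1_m$. The estimate in Theorem \ref{thm:instab}(1) follows from the last display and \eqref{limit}. Continuity in $\eta\ne0$ follows from that of the initial data.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:instab}(2)]
For each fixed $t<0$ near $0$, we have $u_n(t)\to u(t)$ in $H^1_m$. Thus $(\zeta_n,p_n,\eps_n)(t)\to(\zeta,p,\eps)(t)$, for suitable lifts of $\gamma_n$. By Section \ref{s:rigid} and a diagonal argument, there are $t_n\to0^-$ for which the hypotheses of Lemma \ref{lem:limit} hold. Also $E[u_n]\to E[u]$, which is the value in \eqref{ME}. The lemma gives the assertions on the blow-up times and on convergence to $u^+$.

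By \eqref{limit}, $\zeta_n(t)/\zeta_n(-t)=-1+O(t^{1/2})+o(1)$. So $(\gamma_n(t)-\gamma_n(-t))/k$ is within $O(t^{1/2})+o(1)$ of an odd multiple of $\pi$. By \eqref{line3}, this multiple is $\pm\pi$.
\end{proof}

\subsection{Proof of Corollary \ref{cor}}
Scattering in one direction is open in $L^2_m$, and $\Sigma=H^{1,1}_m$ embeds densely in the other two spaces. By time reversal, it suffices to show that forward scattering data are dense in $\Sigma$.

We start with a consequence of \eqref{weight}. Let $u_n$ be solutions of bounded energy on the closed interval between $t'$ and $t''$. Suppose that $u_n(t)$ converges in $H^1_m$ at each $t\ne t'$ of this interval, and that $ru_n(t')$ converges in $L^2$. With $\psi=(r-R)_+$, dominated convergence gives
\[
\lim_{R\to\infty}\limsup_{n\to\infty}\|\psi u_n(t'')\|=0.
\]
Hence $u_n(t'')$ converges in $\Sigma$. In particular, the flow maps are homeomorphisms between open subsets of $\Sigma$.

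We claim that the forward lifespan $T_+$ is unbounded on every nonempty open set $O\subset\Sigma$. We may assume that $O$ is bounded, so that one $T_1$ works for all its elements. Suppose that $T^*=\sup_OT_+<\infty$. Choose $u_0\in O$ with $T:=T_+(u_0)>T^*-T_1$. Translate time so that its solution $u$ has $u(-T)=u_0$ and blows up at $0^-$. By \eqref{weight}, $\|ru(t)\|$ is bounded, so the profile of $u$ satisfies $rz^*\in L^2$. The family constructed above then satisfies $ru^{(\eta)}(0)\to rz^*$ in $L^2$. By Theorem \ref{thm:instab}(1) and continuous dependence, $u^{(\eta)}(t)\to u(t)$ in $H^1_m$ for $-T\le t<0$. Therefore $u^{(\eta)}(-T)\to u_0$ in $\Sigma$. For small $\eta$, these data lie in $O$ and have lifespan larger than $T+T_1>T^*$. This contradiction proves the claim.

Now let $O$ be any nonempty open subset of $\Sigma$. By the claim, the values at time $1$ of solutions starting in $O$ form a nonempty open set $O_1$. Apply the claim again, to the open set $e^{-ir^2/4}O_1$. It gives a solution $\tilde u$ on $[-1,0]$ with $\tilde u(-1)\in e^{-ir^2/4}O_1$. Then $\mathcal C\tilde u$ is a solution on $[1,\infty)$ with $\mathcal C\tilde u(1)\in O_1$. Its $L^4_{t,x}$ norm equals that of $\tilde u$ on $[-1,0)$, which is finite. So some element of $O$ scatters forward in time.\qed

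\section{Unconditional uniqueness}\label{s:uniq}

We prove Theorem \ref{thm:uniq}. Let $u_1$ and $u_2$ have the same blow-up data, and decompose each as in Section \ref{s:mod}. Choose the lifts $\gamma_j$ with the same limit. Write $\delta f=f_1-f_2$ for any quantity $f$, and let $\lambda=\lambda_1\sim|t|$. By Section \ref{s:rigid},
\begin{equation}\label{apriori}
d(t):=\frac{|\delta\zeta|}{|t|}+|\delta p|+\|\delta\eps\|\to0,\qquad\|\delta v(t)\|\to0\qquad\text{as }t\to0^-.
\end{equation}
For small $T>0$, define
\[
\cD=\sup_{-T\le t<0}\Big(d(t)+\|\delta v(t)\|+\|\delta v/r\|_{L^2_{I_t}L^2}\Big).
\]
This is finite by \eqref{dyadic}. Below, constants may depend on $u_1$ and $u_2$, but not on $T$. Assume that $\cD>0$, and put
\[
\mathfrak h=1+h_1+h_2+\cD^{-1}\|\delta v/r\|.
\]
Then $\|\mathfrak h\|_{L^2_{I_t}}\lesssim1$, so $\int_t^0\mathfrak h\lesssim|t|^{1/2}$.

\subsection{Estimates of the differences}
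By \eqref{param},
\[
|\delta\log\lambda|+|\delta\gamma|+|\delta\beta|+\lambda|\delta\sigma|\lesssim d.
\]
For each fixed profile $f$ used in Section \ref{s:mod}, the function $\Lambda f$ obeys the same bounds that we used for $f$. Hence $\delta(f_{\lambda,\gamma})$ and $\delta(f_\lambda)$ obey those bounds with an extra factor $d$. For example, $|\delta q|\lesssim dQ_\lambda$ and $|\delta a_q|\lesssim d$. It also follows that $\|\delta w\|\lesssim\cD$.

By \eqref{expand} and the orthogonality conditions,
\[
L_{q_1}\delta\eps=\delta w-(L_{q_1}-L_{q_2})\eps_2-\delta\big(N_q(\eps)\big),\qquad\big(\delta\eps,(\cZ_j)_{\lambda_1,\gamma_1}\big)_r=-\big(\eps_2,\delta(\cZ_j^\sharp)\big)_r.
\]
The first expression is $O(\cD)$ in $L^2$ by \eqref{lip}, and the second is $O(\lambda d)$. So \eqref{coer} gives
\[
\|\delta\eps\|_{H^1}\lesssim\cD.
\]

We now subtract the identities of Section \ref{s:mod} for $u_1$ and $u_2$. Their terms are multilinear in the rescaled profiles, $\eps$, $w$, $v$, and the parameters. In each resulting term, one factor is replaced by its difference. By the bounds above, this multiplies the earlier estimate by $\cD$, with $h$ replaced by $\mathfrak h$. From \eqref{W}, and from the definition of $\Theta$, we obtain
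\[
|\delta W|\lesssim\cD\omega_\lambda,\qquad|\delta\Theta|+|\delta\br{Wv,\varphi_\lambda}|+\lambda^{-1}|\delta\br{v,\tilde\varphi_\lambda}|\lesssim\cD\mathfrak h.
\]
Only the proof of \eqref{Wcrude} is repeated here; \eqref{Wfine} is not needed.

In the difference of the systems \eqref{system}, the first term on the right is $O(\cD\min(\mathfrak h,\lambda^{-1}))$. The second is $O(\cD)$, by the Lipschitz bound for $L_{q+\eps}-L_q$. The differences of the pairings with $\eps$ are $O(\lambda\cD)$, so the last two terms are $O(\cD+\lambda|\delta\mu|)$. Thus
\[
|\delta\mu|\lesssim\cD\min(\mathfrak h,\lambda^{-1}),\qquad|\delta(\lambda_t/\lambda)|\lesssim\cD/\lambda.
\]
Inserting these bounds into \eqref{epseq}, \eqref{betat}, and \eqref{peq}, and using $\omega_\lambda\lesssim\lambda^{-1}$ in \eqref{betat}, we get
\begin{equation}\label{diffmod}
\|\partial_t\delta\eps\|_{H^{-1}}+\lambda|\delta\beta_t|\lesssim\cD,\qquad|\delta p_t|\lesssim\cD\mathfrak h.
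\end{equation}

We integrate from $0$, using \eqref{apriori}. First, $|\delta p|\lesssim\cD|t|^{1/2}$. Second, $\|\delta\eps\|_{H^{-1}}\lesssim\cD|t|$, so $\|\delta\eps\|\lesssim\cD|t|^{1/2}$ by interpolation. Third, \eqref{zeta} gives $|\delta\zeta_t|\lesssim\cD(|t|^{1/2}+|t|\mathfrak h)$, so $|\delta\zeta|\lesssim\cD|t|^{3/2}$. In summary,
\begin{equation}\label{dgain}
d(t)\lesssim\cD|t|^{1/2}.
\end{equation}

\subsection{Proof of uniqueness}
By \eqref{veq},
\[
i\partial_t\delta v=\cH_\lambda\delta v+\Gamma,\qquad\Gamma=\delta G-(Q_{\lambda_1}^2-Q_{\lambda_2}^2)v_2.
\]
The estimates of the previous subsection give
\[
|\delta G|\lesssim\omega_\lambda\big(|\delta v|+\cD|v_2|\big)+\cD\lambda^{-1}\varphi_\lambda,\qquad|Q_{\lambda_1}^2-Q_{\lambda_2}^2|\lesssim\cD|t|^{1/2}Q_\lambda^2.
\]
By Lemma \ref{lem:source} and \eqref{dyadic},
\[
\|\Gamma\|_{\cN(I_t)}\lesssim\cD|t|^{3/8}.
\]
We have $\partial_t\|\delta v\|^2=2\Im\br{\Gamma,\delta v}$, and $\delta v\to0$ at $t=0$. Applying \eqref{dual} on dyadic intervals and summing, we find
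\[
\|\delta v(t)\|^2\lesssim\cD^2|t|^{3/8}.
\]
Next, since $v_j\perp\varphi_{\lambda_j}$, \eqref{tail} gives
\[
\lambda^{-1}|\br{\delta v,\varphi_{\lambda_1}}|=\lambda^{-1}|\br{v_2,\varphi_{\lambda_1}}|\lesssim d\,h_2.
\]
Divide $I_t$ into a bounded number of intervals on which $\lambda$ varies by a factor of at most $1+c_0$. Proposition \ref{prop:smooth} and \eqref{dgain} yield $\|\delta v/r\|_{L^2_{I_t}L^2}\lesssim\cD|t|^{3/16}$.

Altogether, $\cD\lesssim T^{3/16}\cD$, which is impossible for small $T$. Hence $\cD=0$. So $u_1=u_2$ near $t=0$, and then on their whole common interval by the local theory.\qed

\end{document}
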